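\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}[lemma]
\newtheorem{problem}{Problem}

\newcommand{\Ot}{\tilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\hd}{\hat\delta}
\newcommand{\td}{\tilde\delta}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\Reminder}[2]{\medskip\noindent\textbf{Reminder of Theorem~\ref{#1}.} \textit{#2}\medskip}

\newcommand{\StatePSP}{For every integer $k\ge 2$, the distances between $n$ given pairs of vertices can be approximated with stretch $k$ in $\Ot(mn^{1/k}+n^{1+5/k})$ time, and with stretch $k+3$ in $\Ot(mn^{1/k}+n^{1+2/k})$ time.}
\newcommand{\StateOracle}{For every integer $k\ge 2$, there is a distance oracle with stretch $k$, size $\Ot(mn^{1/k})$ and query time $\Ot(n^{1/k})$. It can be constructed in $\Ot(mn^{2/k})$ time.}

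\title{Halving the stretch of $n$-pairs shortest paths\\ and of sparse distance oracles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the approximation of distances in undirected graphs with $n$ vertices, $m$ edges and positive real edge lengths. In $\Ot(mn^{1/k})$ time, shortest cycles can be approximated with stretch about $k$, whereas the distance oracle of Thorup and Zwick has stretch $2k-1$. We remove this factor of two in two settings.

First, we approximate the distances between $n$ given pairs with stretch $k+3$ in $\Ot(mn^{1/k}+n^{1+2/k})$ time, and with stretch $k$ in $\Ot(mn^{1/k}+n^{1+5/k})$ time. The best previous stretch within the former time bound was $1.622k$, due to Kadria, Roditty and Vassilevska Williams.

Second, we construct a distance oracle with stretch $k$, size $\Ot(mn^{1/k})$ and query time $\Ot(n^{1/k})$. In sparse graphs, the best previous stretch for this size and query time was $2k-O(1)$.
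\end{abstract}

\section{Introduction}

Shortest cycles and shortest paths in undirected graphs are approximated with the same tool, the vertex hierarchy of Thorup and Zwick~\cite{TZ05}. For every integer $k\ge1$ it yields a \emph{distance oracle} of size $\Ot(n^{1+1/k})$ that is built in $\Ot(mn^{1/k})$ time and answers queries in $O(k)$ time.\footnote{$\Ot$ hides factors polylogarithmic in $n$. Throughout the paper, graphs are undirected and have positive real edge lengths. Our algorithms are randomized. The stretch bounds always hold, and the time and size bounds hold with high probability.} The oracle has \emph{stretch} $2k-1$, meaning that every answer lies between the distance and $2k-1$ times the distance.

For cycles, much better trade-offs are known. Kadria, Roditty and Vassilevska Williams~\cite{KRV26a}, completing the work of~\cite{KRSVZ23}, approximate the girth with stretch $2k/3$ in $\Ot(m+n^{1+2/k})$ time, and Kadria~\cite{Kad26} derandomized this result. Dalirrooyfard, Jin, Vassilevska Williams and Wein~\cite{DJVW22} approximate the shortest cycle through every vertex with stretch $k+\eps$ in $\Ot(mn^{1/k})$ time. These algorithms benefit from the fact that a cycle has no endpoints: a search that touches it anywhere reaches all its vertices within half of its length.

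The corresponding problem for paths is \emph{$n$-pairs shortest paths} ($n$-PSP): given $n$ pairs of vertices, estimate the distance of each pair. Equivalently, given $n$ candidate edges, estimate the length of the shortest cycle that each of them would close. This raises the question of whether paths are really harder to approximate than cycles.

\begin{problem}\label{P-1}
Can $n$-PSP be approximated with stretch $k$ in $\Ot(mn^{1/k})$ time?
\end{problem}

The stretch $2k-1$ of~\cite{TZ05} was lowered to $2k-2$ in~\cite{DJVW22}, and to $2k-3$ by Chechik, Hoch and Lifshitz~\cite{CHL25}. Allowing $\Ot(mn^{1/k}+n^{1+2/k})$ time, the latter paper also obtained stretch about $4k/3$, with an additive error that depends on the longest edge of the path. Within the same time, Kadria, Roditty and Vassilevska Williams~\cite{KRV26b} obtained a purely multiplicative stretch of $1.622k$. To our knowledge this is the best previous bound. We prove the following.

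\begin{theorem}\label{T-psp}
\StatePSP
\end{theorem}

This solves Problem~\ref{P-1} for $m\ge n^{1+4/k}$, and solves it up to an additive $3$ in the stretch for $m\ge n^{1+1/k}$. The pairs need not be known in advance: after the preprocessing, any pair is answered in $\Ot(n^{2/k})$ time.

\paragraph{Distance oracles for sparse graphs.}
Under Erd\H{o}s' girth conjecture the size of the Thorup--Zwick oracle is optimal, but the graphs that show this are as large as the oracle. For graphs with $m=\Ot(n)$ edges, P\u{a}tra\c{s}cu, Roditty and Thorup~\cite{PR14,PRT12} gave conditional evidence that stretch $k$ with constant query time needs size about $n^{1+2/(k+1)}$. A larger query time is known to help for small stretch~\cite{AGH11,AG13}. For large $k$, with size $\Ot(n^{1+1/k})$ and query time $\Ot(n^{1/k})$, the best stretch we know of is $2k-5$, due to Kadria and Roditty~\cite{KR25}. Here too we gain a factor of two.

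\begin{theorem}\label{T-oracle}
\StateOracle
\end{theorem}

For odd $k$, the Thorup--Zwick oracle with stretch $k$ has size $\Ot(n^{1+2/(k+1)})$, and the girth conjecture makes this optimal when $m\ge n^{1+2/(k+1)}$. We improve on it at every polynomially lower density.

\begin{theorem}\label{T-density}
Let $k\ge3$ be odd, let $n\le m\le n^{1+2/(k+1)}$, and let $q=n^{1/k}(m/n)^{(k-1)/(2k)}$. There is a distance oracle with stretch $k$, size $\Ot(nq)$, query time $\Ot(q)$ and construction time $\Ot(nq^2)$.
\end{theorem}

\paragraph{$n$-PSP in very sparse graphs.}
When $m<n^{1+1/k}$, the second term in the running times of Theorem~\ref{T-psp} dominates, and Problem~\ref{P-1} remains open. In this range we improve the stretch from $2k-O(1)$ to about $4k/3$.

\begin{theorem}\label{T-fast}
For every integer $k\ge2$, a distance oracle with stretch $\lceil 4k/3\rceil-1$ and query time $\Ot(n^{1/k})$ can be constructed in $\Ot(mn^{1/k})$ time.
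\end{theorem}

We do not improve the trade-off for the girth itself, and we prove no lower bounds.

\paragraph{Earlier ideas that we use.}
Pivots and bunches are from~\cite{TZ05}. Tables indexed by pairs of bunch vertices, and queries that scan the product of two bunches, are from~\cite{CHL25}. Table entries formed from an edge and a pivot of one of its endpoints are in the spirit of the last phase of the girth algorithms of~\cite{KRSVZ23,KRV26a} and of the heavy-edge technique of~\cite{KRV26b}. Unequal sampling rates and a half level, used to reach both parities of $k$, follow~\cite{KRV26a}. The ball intersection argument and the sampling by degree follow~\cite{PR14,AGH11}. Trading the level of a vertex against its distance is reminiscent of the exponential shifts of Miller, Peng and Xu~\cite{MPX13}. The main new steps are Lemmas~\ref{L-average} and~\ref{L-double}.

\section{Preliminaries}

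Let $G=(V,E,\ell)$ be a graph with $\ell:E\to(0,\infty)$, and let $\delta(u,v)$ be the distance between $u$ and $v$. By adding very long edges we may assume that $G$ is connected and that $\mu=m/n\ge1$. We also assume that $k\le\log_2 n$, since a larger $k$ changes $n^{1/k}$ only by a constant factor.

Let $r_0,\dots,r_L\ge1$ be reals whose product is at least $n$, where $L=O(\log n)$. The \emph{hierarchy with ratios $r_0,\dots,r_L$} is a sequence $V=A_0\supseteq A_1\supseteq\cdots$ sampled as follows, with all choices independent. A vertex $v$ joins $A_1$ with probability $\min\{1,(1+\deg(v)/\mu)/r_0\}$. For $1\le i<L$, a vertex of $A_i$ joins $A_{i+1}$ with probability $1/r_i$. For $i>L$ we set $A_i=\emptyset$ and $r_i=1$.

Let $h_i(v)=\delta(v,A_i)$, which is $\infty$ if $A_i=\emptyset$. If $A_i\ne\emptyset$, the \emph{pivot} $p_i(v)$ is a vertex of $A_i$ closest to $v$. By the triangle inequality, $h_i(u)\le h_i(v)+\delta(u,v)$. For an integer $g\ge0$, the \emph{bunch of level $i$ and depth $g$} is
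\[
B_i^g(v)=\{w\in A_i \mid \delta(v,w)<h_{i+g}(v)\}.
\]
We will repeatedly use the following restatement of this definition:
\begin{equation}\label{e-fail}
\text{if } w\in A_i\setminus B_i^g(v), \text{ then } h_{i+g}(v)\le\delta(v,w).
\end{equation}
Note that $B_i^0(v)=\emptyset$. The next lemma is essentially from~\cite{TZ05}. We include a proof because our ratios and depths vary.

\begin{lemma}\label{L-bunch}
With high probability, for all $v$, $i$ and $g$,
\[
|A_i|=\Ot(r_i\cdots r_L),\qquad |B_i^g(v)|=\Ot(r_i\cdots r_{i+g-1}),\qquad \sum_{w\in B_0^1(v)}\deg(w)=\Ot(\mu r_0).
\]
All pivots and all values $h_i(v)$ can be computed in $\Ot(m)$ time. For given $i$ and $g$, the bunches $B_i^g(v)$ of all vertices $v$, with their distances from $v$, can be computed in $\Ot(m\,r_i\cdots r_{i+g-1})$ time.
\end{lemma}
\begin{proof}
Since $\sum_v(1+\deg(v)/\mu)=3n$, the expected size of $A_i$ is at most $3r_i\cdots r_L$, and the first bound follows from Chernoff's inequality. It implies the second bound when $i+g>L$. Otherwise, condition on $A_i$ and sort it by distance from $v$. Each of its vertices reaches $A_{i+g}$ independently with probability at least $1/(r_i\cdots r_{i+g-1})$, and the bunch lies before the first one that does. This gives the second bound. Similarly, a fixed vertex set of total degree $D$ avoids $A_1$ with probability at most $e^{-D/(\mu r_0)}$, which gives the third.

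One run of Dijkstra's algorithm from each set $A_i$ gives the pivots. For $w\in A_i$, let $C(w)=\{v\mid w\in B_i^g(v)\}$. If $v\in C(w)$ and $u$ is on a shortest path from $w$ to $v$, then $h_{i+g}(u)\ge h_{i+g}(v)-\delta(u,v)>\delta(w,u)$, so $u\in C(w)$. Hence Dijkstra's algorithm from $w$, pruned at the vertices outside $C(w)$, finds $C(w)$ and scans only edges incident to it. The total time is $\Ot(n+\sum_v\deg(v)|B_i^g(v)|)$.
\end{proof}

Our algorithms keep a \emph{table} $H$, implemented as a search tree indexed by unordered pairs of not necessarily distinct vertices. A missing entry has value $\infty$. To \emph{offer} $x$ to $H[a,b]$ is to set $H[a,b]\gets\min\{H[a,b],x\}$. Every value that we offer is the length of a walk between $a$ and $b$. Consequently, every estimate that we return is the length of a walk between the two queried vertices, and only upper bounds on the estimates need a proof.

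When analyzing a query $(s,t)$ with $s\ne t$, we scale the lengths so that $\delta(s,t)=1$. We fix a shortest path $P$ between $s$ and $t$, and denote the returned estimate by $\hd$.

\section{Technical overview}

\paragraph{Cutting the path away from its middle.}
The query of Thorup and Zwick looks for one vertex in the bunches of both $s$ and $t$. If that vertex is at distance $\rho$ from $P$, the estimate is at most $1+2\rho$. With a table of pairs one can cut $P$ into two pieces and use a different vertex for each piece. If these vertices are at distances $\rho_s$ and $\rho_t$ from their pieces, the estimate is at most $1+2\rho_s+2\rho_t$.

Suppose for simplicity that $h_i(v)=h(i)$ for all $v\in P$. A piece of length $\tau$ can be served by a pivot of any level at which $h$ grows by more than $\tau$. Consider a function $h$ whose slope is just below $1/2$ for $2k/3$ levels and is just above $1$ afterwards. Cutting $P$ in the middle gives $\rho_s=\rho_t\approx k/3$, and hence stretch $4k/3$. Cutting it slightly to one side lets the shorter piece be served at level $0$, and this halves the error.

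In general, we serve a piece of length $\tau$ at the level $i$ that maximizes $\tau i-h(i)$. A stretch of levels on which $h$ has slope $\sigma$ is then climbed only when $\tau\ge\sigma$. For a uniformly random $\tau\in(0,1)$, it costs $\sigma(1-\sigma)\le1/4$ per level in expectation. The two pieces together cost at most $(k-1)/2$, so some cut gives stretch $k$. The cut appears only in the analysis.

The cut usually falls inside an edge, and we cannot afford the product of two bunches for every edge. Instead, the vertex serving the longer piece is carried across this one edge into a deeper bunch. To keep the table at size $n^{2/k}$ per vertex, we divide the total depth between the two pieces according to the position of the edge.

\paragraph{Two levels for one traversal.}
In sparse graphs we cannot afford the product of two bunches even once per vertex. We therefore multiply a bunch only by a pivot, once in the table and once in the query. Follow $p_j(t)$ along $P$ until it first drops out of a bunch. At that vertex a pivot of level $j+1$ takes over, and the table records the exchange. Either the new pivot is in the bunch of $s$ and the query succeeds, or $s$ is close to $A_{j+2}$. Thus a failed traversal of $P$ gains two levels instead of one.

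This query pays for two pivots, so it gives stretch $k$ only in the lower half of the hierarchy. In the upper half we use bunches of depth two. These are too large to store. However, after replacing each vertex by its pivot of the complementary level, only $\Ot(n^{1+1/k})$ distinct pairs remain.

\section{Algorithm for $n$-pairs shortest paths}\label{S-psp}

This section proves our main theorem.

\Reminder{T-psp}{\StatePSP}

The algorithm has three parameters: a depth $K$, a ratio $r$, and a set $\Gamma$ of pairs of depths. The two parts of the theorem use the following two versions.
\begin{itemize}
\item The \emph{coarse} version has $K=1$, $r=n^{1/k}$ and $\Gamma=\{(1,4)\}$.
\item The \emph{fine} version has $K=\lceil(\log_2n)/k\rceil$, $r=2$ and $\Gamma=\{(g,2K+1-g)\mid 1\le g\le K\}$.
\end{itemize}
In both versions $n^{1/k}\le r^K\le2n^{1/k}$.

In the initialization phase, the algorithm samples a hierarchy with $L=kK-1$ and all ratios equal to $r$. It computes the pivots and the bunches of depth at most $K$. Let $B(v)$ consist of all pivots of $v$ and all vertices in the sets $B_i^K(v)$.

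In Phase 1, for every vertex $u$ and all $a,b\in B(u)$, it offers $\delta(a,u)+\delta(u,b)$ to $H[a,b]$.

In Phase 2, for every edge $(u,v)$ in both orientations, every pivot $a$ of $u$ and every $b\in B(v)$, it offers $\delta(a,u)+\ell(u,v)+\delta(v,b)$ to $H[a,b]$.

In Phase 3, it computes for every vertex $u$ the finite values among
\[
\td(u,b)=\min\{\ell(u,v)+\delta(v,b)\mid (u,v)\in E,\ b\in B(v)\}.
\]
Let $X_j^{g'}(u)=\{b\in A_j\mid \td(u,b)<h_{j+g'}(u)\}$. For all $(g,g')\in\Gamma$, all levels $i,j$, all $a\in B_i^g(u)$ and all $b\in X_j^{g'}(u)$, it offers $\delta(a,u)+\td(u,b)$ to $H[a,b]$.

Given a pair $(s,t)$, the algorithm returns
\[
\hd=\min\{\delta(s,a)+H[a,b]+\delta(b,t)\mid a\in B(s),\ b\in B(t)\}.
\]
This estimate is symmetric in $s$ and $t$. We begin with the running time.

\begin{lemma}\label{L-time}
The preprocessing takes $\Ot(mn^{1/k}+n^{1+5/k})$ time in the coarse version and $\Ot(mn^{1/k}+n^{1+2/k})$ time in the fine version. A query takes $\Ot(n^{2/k})$ time.
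\end{lemma}
\begin{proof}
By Lemma~\ref{L-bunch}, $|B(v)|=\Ot(n^{1/k})$, which gives the query time. The initialization, Phase~2 and the computation of $\td$ take $\Ot(mn^{1/k})$ time, and Phase~1 takes $\Ot(n^{1+2/k})$ time. Since $\td(u,b)\ge\delta(u,b)$, we have $X_j^{g'}(u)\subseteq B_j^{g'}(u)$, and so $|X_j^{g'}(u)|=\Ot(r^{g'})$. Phase~3 therefore makes $\Ot(nr^{g+g'})$ offers for each $(g,g')\in\Gamma$. The factor $r^{g+g'}$ equals $n^{5/k}$ in the coarse version and is $O(n^{2/k})$ in the fine version.
\end{proof}

The place at which we cut $P$ comes from the following lemma. Step functions have finitely many steps.

\begin{lemma}\label{L-average}
Let $\Theta\subseteq[0,\kappa]$ be a finite set containing $0$. Let $f:(0,1)\times\Theta\to[0,\infty)$ satisfy $f(\tau,0)=0$, and assume that $f(\cdot,\theta)$ is a nonincreasing step function for every $\theta$. Let $\theta(\tau)$ be the largest $\theta\in\Theta$ that maximizes $\tau\theta-f(\tau,\theta)$, and let $\rho(\tau)=f(\tau,\theta(\tau))$. Then
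\[
\int_0^1\rho(\tau)\,d\tau\le\frac{\kappa}{4}.
\]
\end{lemma}
\begin{proof}
Let $\varphi(\tau)=\tau\theta(\tau)-\rho(\tau)$ be the value of the maximum. It is nonnegative because $0\in\Theta$. The function $\varphi$ is piecewise linear, its slope is $\theta(\tau)$ except at finitely many points, and its jumps are upward because $f$ is nonincreasing in $\tau$. Hence $\varphi(\tau)\ge\int_0^\tau\theta(x)\,dx$. Integrating this inequality gives $\int_0^1\varphi(\tau)\,d\tau\ge\int_0^1(1-\tau)\theta(\tau)\,d\tau$. Therefore
\[
\int_0^1\rho(\tau)\,d\tau=\int_0^1\bigl(\tau\theta(\tau)-\varphi(\tau)\bigr)\,d\tau\le\int_0^1(2\tau-1)\theta(\tau)\,d\tau\le\kappa\int_{1/2}^1(2\tau-1)\,d\tau=\frac\kappa4.\qedhere
\]
\end{proof}

We apply the lemma to two functions $f_s$ and $f_t$, one for each end of $P$, and obtain step functions $\rho_s$ and $\rho_t$. The average of $\rho_s(\tau)+\rho_t(1-\tau)$ is at most $\kappa/2$, so there is an interval of values of $\tau$ on which
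\begin{equation}\label{e-cut}
\rho_s(\tau)+\rho_t(1-\tau)\le\kappa/2 .
\end{equation}
We choose $\tau$ in this interval that is not the distance from $s$ of a vertex of $P$. Then there is an edge $(u,v)$ of $P$ with $\delta(s,u)<\tau<\delta(s,v)$, which we call the \emph{cut edge}. In both applications $f_s$ and $f_t$ are defined symmetrically. By exchanging $s$ and $t$ if necessary, we may thus assume that $\tau\le1/2$.

\begin{lemma}\label{L-coarse}
In the coarse version, $\hd\le k$.
\end{lemma}
\begin{proof}
Let $\Theta=\{i\mid A_i\ne\emptyset\}$ and $\kappa=k-1$. For $z\in\{s,t\}$ let
\[
f_z(\tau,i)=\min\{h_i(y)\mid y\in P,\ \delta(z,y)\le\tau\}.
\]
Choose $\tau\le1/2$ and the cut edge $(u,v)$ as above. Let $P_s$ be the part of $P$ from $s$ to $u$, and let $P_t$ be the part from $v$ to $t$. Let $\alpha$ be the largest maximizer for $f_s$ at $\tau$, and let $\beta$ be the largest maximizer for $f_t$ at $1-\tau$. Write $\rho_s=\rho_s(\tau)$ and $\rho_t=\rho_t(1-\tau)$.

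There is a vertex $a\in A_\alpha$ at distance $\rho_s$ from a vertex of $P_s$, and a vertex $b\in A_\beta$ at distance $\rho_t$ from a vertex of $P_t$. Hence
\begin{equation}\label{e-detour}
\delta(s,a)+\delta(a,u)\le\delta(s,u)+2\rho_s,\qquad \delta(v,b)+\delta(b,t)\le\delta(v,t)+2\rho_t .
\end{equation}
Since $\alpha$ and $\beta$ are the largest maximizers, for every $g\ge1$ we have
\begin{equation}\label{e-max}
h_{\alpha+g}(y)>\rho_s+g\tau\ \text{ for } y\in P_s,\qquad h_{\beta+g}(y)>\rho_t+g(1-\tau)\ \text{ for } y\in P_t .
\end{equation}
This holds also when the level in question is empty, as the left side is then infinite.

Every $y\in P_s$ satisfies $\delta(y,a)\le\rho_s+\tau<h_{\alpha+1}(y)$. Thus $a\in B_\alpha^1(s)\cap B_\alpha^1(u)$. In the same way, $b\in B_\beta^1(t)\cap B_\beta^1(v)$. Next we carry $b$ across the cut edge. On the one hand,
\[
\td(u,b)\le\ell(u,v)+\delta(v,b)\le\rho_t+1 .
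\]
On the other hand, \eqref{e-max} and $\tau\le1/2$ give
\[
h_{\beta+4}(u)\ge h_{\beta+4}(v)-1>\rho_t+4(1-\tau)-1\ge\rho_t+1 .
\]
So $b\in X_\beta^4(u)$, and Phase~3 ensures that $H[a,b]\le\delta(a,u)+\ell(u,v)+\delta(v,b)$. The query examines the pair $(a,b)$. By \eqref{e-detour} and \eqref{e-cut}, we get $\hd\le1+2\rho_s+2\rho_t\le k$.
\end{proof}

\begin{lemma}\label{L-fine}
In the fine version, $\hd\le k+3$.
\end{lemma}
\begin{proof}
Let $\Theta=\{i/K\mid A_i\neq\emptyset\}$ and $\kappa=k$. For $z\in\{s,t\}$ let $f_z(\tau,i/K)=h_i(z)$. Choose $\tau\le1/2$ and the cut edge $(u,v)$ as above. Let $\alpha/K$ and $\beta/K$ be the largest maximizers for $f_s$ at $\tau$ and for $f_t$ at $1-\tau$. Write $\rho_s=h_\alpha(s)$ and $\rho_t=h_\beta(t)$. By \eqref{e-cut}, it suffices to show that $\hd\le3+2\rho_s+2\rho_t$.

\begin{claim}\label{C-return}
Let $w$ be a vertex and let $g\ge0$ be an integer.
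\begin{enumerate}
\item If $(g+K)\tau\ge2K\delta(s,w)$ and $h_{\alpha+g}(w)\le\rho_s+\delta(s,w)$, then $p_{\alpha+g}(w)\in B(s)$.
\item If $(g+K)(1-\tau)\ge2K\delta(t,w)$ and $h_{\beta+g}(w)\le\rho_t+\delta(t,w)$, then $p_{\beta+g}(w)\in B(t)$.
\end{enumerate}
\end{claim}
\begin{proof}
For the first part,
\[
\delta(s,p_{\alpha+g}(w))\le\rho_s+2\delta(s,w)\le\rho_s+\tau(g+K)/K<h_{\alpha+g+K}(s),
\]
where the last inequality holds because $\alpha/K$ is the largest maximizer. Hence $p_{\alpha+g}(w)\in B_{\alpha+g}^K(s)$. The second part is proved in the same way.
\end{proof}

Let $x=\delta(s,u)<\tau$, and let
\[
g=\max\{0,\lceil(2x/\tau-1)K\rceil\}.
\]
Then $0\le g\le K$ and $(g+K)\tau\ge2Kx$.

We choose a vertex $a$ for the first piece. If $p_\alpha(s)\in B_\alpha^g(u)$, let $a=p_\alpha(s)$. Otherwise $h_{\alpha+g}(u)\le\rho_s+x$ by \eqref{e-fail}, and we let $a=p_{\alpha+g}(u)$, which is in $B(s)$ by Claim~\ref{C-return}. In both cases
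\begin{equation}\label{e-left}
a\in B(s)\cap B(u)\quad\text{and}\quad\delta(s,a)+\delta(a,u)\le2\rho_s+3x .
\end{equation}
We choose a vertex $b$ for the second piece in the same way, with depth $K$. If $p_\beta(t)\in B_\beta^K(v)$, let $b=p_\beta(t)$. Otherwise $h_{\beta+K}(v)\le\rho_t+\delta(v,t)$, and we let $b=p_{\beta+K}(v)$. Claim~\ref{C-return} applies because $\delta(v,t)<1-\tau$. In both cases
\begin{equation}\label{e-right}
b\in B(t)\cap B(v)\quad\text{and}\quad\delta(v,b)+\delta(b,t)\le2\rho_t+3\delta(v,t).
\end{equation}
By \eqref{e-left} and \eqref{e-right}, we are done if
\begin{equation}\label{e-bridge}
H[a,b]\le\delta(a,u)+\ell(u,v)+\delta(v,b).
\end{equation}
Phase~2 guarantees \eqref{e-bridge} if $a$ is a pivot of $u$ or $b$ is a pivot of $v$. We may therefore assume that $a=p_\alpha(s)\in B_\alpha^g(u)$ and $b=p_\beta(t)$. In particular $g\ge1$, since bunches of depth $0$ are empty. Let $g'=2K+1-g$, so that $(g,g')\in\Gamma$. If $b\in X_\beta^{g'}(u)$, then Phase~3 guarantees \eqref{e-bridge}.

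It remains to treat the case $b\notin X_\beta^{g'}(u)$, in which
\[
h_{\beta+g'}(u)\le\td(u,b)\le\ell(u,v)+\delta(v,b)\le\rho_t+(1-x).
\]
Since $x<\tau\le1/2$, we have
\[
\frac x\tau+\frac{1-x}{1-\tau}=2+(\tau-x)\Bigl(\frac1{1-\tau}-\frac1\tau\Bigr)\le2 .
\]
Since $g\ge1$, we also have $g<(2x/\tau-1)K+1$. Together these give
\[
g'+K=3K+1-g>2K\Bigl(2-\frac x\tau\Bigr)\ge2K\,\frac{1-x}{1-\tau}.
\]
By Claim~\ref{C-return} with $w=u$ and depth $g'$, the pivot $b'=p_{\beta+g'}(u)$ is in $B(t)$. Moreover, $\delta(u,b')+\delta(b',t)\le2\rho_t+3(1-x)$. Both $a$ and $b'$ are in $B(u)$, so Phase~1 ensures that $H[a,b']\le\delta(a,u)+\delta(u,b')$. Together with \eqref{e-left}, this gives $\hd\le3+2\rho_s+2\rho_t$.
\end{proof}

Lemmas~\ref{L-time}, \ref{L-coarse} and~\ref{L-fine} prove Theorem~\ref{T-psp}.

\section{Distance oracles for sparse graphs}\label{S-oracle}

This section proves Theorems~\ref{T-oracle}, \ref{T-density} and~\ref{T-fast}, all with one construction.

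\Reminder{T-oracle}{\StateOracle}

The construction uses a hierarchy with $L=k-1$ whose ratios have product exactly $n$, a set $\TT$ of \emph{table levels}, and a set $\QQ$ of \emph{query levels}. There are two settings.
\begin{itemize}
\item In the \emph{uniform} setting, used for Theorems~\ref{T-oracle} and~\ref{T-fast}, all ratios are $n^{1/k}$ and $\TT=\QQ=\{0,\dots,k-1\}$.
\item In the \emph{alternating} setting, used for Theorem~\ref{T-density}, $k$ is odd, $\TT=\{0,2,\dots,k-3\}$ and $\QQ=\{1,3,\dots,k-2\}$. We set $r_i=q/\mu$ for $i\in\TT$, and $r_i=q$ for the other levels.
\end{itemize}
In the alternating setting, the assumption $\mu\le n^{2/(k+1)}$ gives $q\ge\mu$, and the product of the ratios is $q^k/\mu^{(k-1)/2}=n$. In this section we write $B_i(v)$ for $B_i^1(v)$, and we skip every operation that refers to a pivot in an empty level.

In the initialization phase, the algorithm computes and stores all pivots and all bunches $B_i(v)$, with their distances.

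In Phase 1, for every edge $(u,v)$ in both orientations, every $j\in\TT$ and every $b\in B_j(v)$, it offers $h_{j+1}(u)+\ell(u,v)+\delta(v,b)$ to $H[p_{j+1}(u),b]$.

In Phase 2, for every vertex $w$, every $v\in B_0(w)$ and every edge $(u,v)$, it offers $\ell(u,v)+\delta(v,w)$ to $H[u,w]$.

In Phase 3, it considers every pair of levels $i,j\ge0$ with $i$ even and $i+j=k-1$, and computes the bunches $B_j^2(v)$. For every vertex $v$ and every $b\in B_j^2(v)$, it offers $h_i(v)+\delta(v,b)$ to $H[p_i(v),b]$. It then discards these bunches. For Theorem~\ref{T-fast} this phase is omitted.

A query $(s,t)$ examines the following values for every level $j$:
\begin{enumerate}
\item[(Q1)] $\delta(s,p_j(t))+h_j(t)$, if $p_j(t)$ belongs to one of the bunches $B_i(s)$;
\item[(Q2)] $\delta(s,a)+H[a,p_j(t)]+h_j(t)$, for every $a$ that is a pivot of $s$ or belongs to $\bigcup_{i\in\QQ}B_i(s)$.
\end{enumerate}
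It does the same with $s$ and $t$ exchanged, and returns the smallest value found.

\begin{lemma}\label{L-size}
In the uniform setting, the size is $\Ot(mn^{1/k})$ and the query time is $\Ot(n^{1/k})$. The construction takes $\Ot(mn^{2/k})$ time, or $\Ot(mn^{1/k})$ time without Phase~3. In the alternating setting, the size is $\Ot(nq)$, the query time is $\Ot(q)$, and the construction takes $\Ot(nq^2)$ time.
\end{lemma}
\begin{proof}
We use Lemma~\ref{L-bunch} throughout. The stored bunches have total size $\Ot(n\max_ir_i)$ and are computed in $\Ot(m\max_ir_i)$ time. Phase~1 makes $\Ot(m\max_{j\in\TT}r_j)$ offers. Phase~2 makes $\Ot(n\mu r_0)$ offers, and $0\in\TT$. A query takes $\Ot(\max_{i\in\QQ}r_i)$ time.

Phase~3 takes $\Ot(m\max_jr_jr_{j+1})$ time, where $j$ ranges over the levels that it uses. This is $\Ot(mn^{2/k})$ in the uniform setting and $\Ot(mq^2/\mu+mq)=\Ot(nq^2)$ in the alternating setting. For given $i$ and $j$, all the entries that it creates lie in $A_i\times A_j$. In the uniform setting, their number is
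\[
\Ot(n^{1-i/k}\cdot n^{1-j/k})=\Ot(n^{1+1/k}).
\]
In the alternating setting both $i$ and $j$ are even, and their number is $\Ot(n^2/(q^2/\mu)^{(k-1)/2})=\Ot(nq)$.
\end{proof}

We turn to the stretch. The following lemma is the main step. Like the other lemmas below, it remains true when $s$ and $t$ are exchanged.

\begin{lemma}\label{L-double}
Let $j\in\TT$ with $j+1\in\QQ$ and $h_j(t)<\infty$. Then $\hd\le4h_j(t)+3$ or $h_{j+2}(s)\le h_j(t)+1$.
\end{lemma}
\begin{proof}
Let $b=p_j(t)$. If $b\in B_j(s)$, then (Q1) gives $\hd\le2h_j(t)+1$. Otherwise, walk along $P$ from $t$ to $s$, and let $u$ be the first vertex with $b\notin B_j(u)$. By \eqref{e-fail},
\[
h_{j+1}(u)\le\delta(u,b)\le h_j(t)+\delta(u,t).
\]
Let $a=p_{j+1}(u)$. Then $\delta(s,a)\le\delta(s,u)+h_{j+1}(u)\le h_j(t)+1$. If $a\notin B_{j+1}(s)$, then \eqref{e-fail} gives $h_{j+2}(s)\le h_j(t)+1$, as required. So assume that $a\in B_{j+1}(s)$.

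If $u=t$, then $a$ is a pivot of $t$ with $\delta(a,t)\le h_j(t)$, and (Q1) gives $\hd\le2h_j(t)+1$. If $u\ne t$, let $v$ be the vertex that precedes $u$ in the walk. Then $b\in B_j(v)$, so Phase~1 ensures that
\[
H[a,b]\le h_{j+1}(u)+\ell(u,v)+\delta(v,b)\le h_{j+1}(u)+\delta(u,t)+h_j(t).
\]
Since $j+1\in\QQ$, the vertex $a$ is examined in (Q2). Therefore
\[
\hd\le\delta(s,u)+2h_{j+1}(u)+\delta(u,t)+2h_j(t)\le4h_j(t)+3.\qedhere
\]
\end{proof}

Lemma~\ref{L-double} preserves the parity of the level. To reach the odd levels we start with half a step.

\begin{lemma}\label{L-half}
In the uniform setting, $\hd=1$ or $h_1(s)+h_1(t)\le1$.
\end{lemma}
\begin{proof}
Suppose that $h_1(s)+h_1(t)>1$. If $h_1(s)>1$, then $p_0(t)=t$ is in $B_0(s)$, and (Q1) gives $\hd=1$. The case $h_1(t)>1$ is symmetric. Otherwise $0<h_1(s)\le1$, so $P$ has an edge $(u,v)$ with $\delta(s,u)<h_1(s)\le\delta(s,v)$. Then $u\in B_0(s)$. Also $v\in B_0(t)$, because $\delta(v,t)\le1-h_1(s)<h_1(t)$. Phase~2 ensures that $H[u,t]\le\delta(u,t)$, and (Q2) with $a=u$ and $j=0$ gives $\hd=1$.
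\end{proof}

\begin{lemma}\label{L-climb}
Let $0\le j\le k$, and suppose that $\hd>\max\{1,2j-1\}$. If $j$ is even, then $h_j(s)\le j/2$ and $h_j(t)\le j/2$. If $j$ is odd and the setting is uniform, then at least one of these two inequalities holds.
\end{lemma}
\begin{proof}
The proof is by induction on $j$. The case $j=0$ is trivial, and the case $j=1$ is Lemma~\ref{L-half}. Let $j\ge2$. In all cases under consideration we have $j-2\in\TT$ and $j-1\in\QQ$. If $h_{j-2}(t)\le(j-2)/2$, then $4h_{j-2}(t)+3\le2j-1<\hd$, and Lemma~\ref{L-double} gives $h_j(s)\le j/2$. The same holds with $s$ and $t$ exchanged.
\end{proof}

\begin{lemma}\label{L-stretch}
If Phase~3 is performed, then $\hd\le k$ in both settings.
\end{lemma}
\begin{proof}
Suppose that $\hd>k$. We show that for every $0\le j\le k+1$ with $j\equiv k-1\pmod 2$, one of $h_j(s)$ and $h_j(t)$ is at most $j/2$. For $j=k+1$ this is a contradiction, because $A_{k+1}=\emptyset$.

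If $2j-1\le k$, the statement follows from Lemma~\ref{L-climb}. Here $j$ is odd only if $k$ is even, and then the setting is uniform. Now let $2j-1>k$, so that $j\ge2$. By induction and symmetry we may assume that $h_{j-2}(t)\le(j-2)/2$. Let $i=k+1-j$. Then $i\ge0$ is even, $i+(j-2)=k-1$, and $2i-1<k$. By Lemma~\ref{L-climb}, $h_i(s)\le i/2$.

Let $b=p_{j-2}(t)$. If $b\in B_{j-2}^2(s)$, then Phase~3 ensures that $H[p_i(s),b]\le h_i(s)+\delta(s,b)$. In this case (Q2) gives
\[
\hd\le2h_i(s)+1+2h_{j-2}(t)\le i+1+(j-2)=k,
\]
contrary to our assumption. Hence $b\notin B_{j-2}^2(s)$, and \eqref{e-fail} gives $h_j(s)\le h_{j-2}(t)+1\le j/2$.
\end{proof}

Lemmas~\ref{L-size} and~\ref{L-stretch} prove Theorems~\ref{T-oracle} and~\ref{T-density}. Without Phase~3, we climb the upper levels one at a time, as in~\cite{TZ05}. The resulting balance between the two parts of the hierarchy is the one that gives the factor $4/3$ in~\cite{CHL25}.

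\begin{proof}[Proof of Theorem~\ref{T-fast}]
Use the uniform setting without Phase~3. The time bounds are given by Lemma~\ref{L-size}. Let $J=\lfloor2k/3\rfloor$ and $\sigma=2k-1-J=\lceil4k/3\rceil-1$. Since $3J\le2k$, we have $2J-1\le\sigma$.

Suppose that $\hd>\sigma$. We show that for every $J\le j\le k$, one of $h_j(s)$ and $h_j(t)$ is at most $j-J/2$. For $j=J$ this is Lemma~\ref{L-climb}, whose proof does not use Phase~3. Assume that $j\le k-1$ and, by symmetry, that $h_j(t)\le j-J/2$. If $p_j(t)\in B_j(s)$, then (Q1) gives $\hd\le1+2j-J\le\sigma$, contrary to our assumption. So \eqref{e-fail} gives $h_{j+1}(s)\le h_j(t)+1\le j+1-J/2$. For $j=k$ the statement contradicts $A_k=\emptyset$.
\end{proof}

\end{document}
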